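\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\H}{\textup{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_{\mathfrak{p}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\SL}{\textup{SL}}

\begin{document}

\title[Weak approximation over all finite extensions]
{Weak approximation on a Calabi--Yau threefold over all finite extensions of the ground field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{weak approximation, extension of the ground field, Calabi--Yau threefold}
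\thanks{\textit{MSC 2020} : 11G35 14G05 14G12 14J32}

\begin{abstract}
We prove that Beauville's Calabi--Yau threefold satisfies weak approximation off the places above $3$ over every number field containing $\sqrt{-3}$. In particular, approximation holds at all places of good reduction, however ramified. For every $i\geq3$ we deduce examples with the same property and a non-zero regular $i$-form. This contrasts with the obstructions known to arise from $1$-forms and $2$-forms. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}
The approximation theorem for the places of a number field $K$ is the starting point of weak approximation on algebraic varieties. Let $X$ be a smooth proper variety over $K$ and $\Sigma$ a finite set of places. One says that $X$ satisfies \emph{weak approximation off $\Sigma$} if $X(K)$ is dense in $\prod_{v\notin\Sigma}X(K_v)$, and \emph{weak approximation} if one may take $\Sigma=\emptyset$.

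Such properties can be lost when the ground field grows. Y. Liang \cite{Liang} showed this for weak approximation on Ch\^atelet surfaces, and for weak approximation with Brauer--Manin obstruction on certain threefolds. H. Wu \cite{Wu} treated arbitrary extensions, assuming a conjecture of Stoll. On the other hand, a rational variety satisfies weak approximation over every extension. The following questions were raised by O. Wittenberg in 2010, see \cite[\S1]{BN}.

\begin{ques}\label{mainquestion}
Suppose that a smooth projective variety $X$ satisfies the Hasse principle and weak approximation over all finite extensions of $K$. Is $X$ rationally connected? Is $\H^i(X,\O_X)=0$ for all $i>0$?
\end{ques}

The vanishing holds for $i=1$, for instance by D. Harari \cite{Harari}. For $i=2$, M. Bright and R. Newton \cite[Theorem C]{BN} proved that if $X$ has a non-zero regular $2$-form, then every prime of good ordinary reduction takes part in a Brauer--Manin obstruction over some finite extension. Thus the question is a serious one at the primes of good reduction, and the next case is $i=3$.

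For varieties with trivial canonical class, the positive results that we know in the literature concern
\newline \indent - Zariski density, for K3 surfaces \cite{BT00} and Calabi--Yau varieties \cite{BHPT,Suzuki};
\newline \indent - the Hilbert property, for K3 surfaces with several elliptic fibrations \cite{CZ,Demeio};
\newline \indent - density at one place at a time, for certain K3 surfaces over $\Q$, by P. Swinnerton-Dyer \cite{SD}, R. Pannekoek \cite{Pannekoek}, and A. Konstantinou, G. Navone and H. Spencer \cite{KNS}.

\textbf{Main results.}
Let $\omega$ be a primitive cube root of unity. Let $E$ be the elliptic curve
$$a_0+a_1+a_2=0,\qquad a_0a_1a_2=s^3,$$
on which $\mu_3$ acts by scaling $s$. Blowing up the $27$ singular points of $E^3/\mu_3$ gives a smooth projective threefold $X$ with trivial canonical bundle \cite{Beauville}. It is not uniruled, and $\H^3(X,\O_X)\neq0$.

\begin{thm}[Theorem \ref{WA}]\label{mainthm}
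Over every number field containing $\omega$, the Calabi--Yau threefold $X$ has rational points and satisfies weak approximation off the places above $3$.
\end{thm}

\begin{cor}[Corollary \ref{forms}]
For every $i\geq3$ there is a smooth projective variety $V$ over $\Q(\omega)$, of Kodaira dimension $i-3$ and with $\H^i(V,\O_V)\neq0$, which has the same properties.
\end{cor}

So both parts of Question \ref{mainquestion} have a negative answer once the single prime $3$ is left out, and the second part fails in every degree $i\geq3$. We do not settle approximation at the places above $3$, so Theorem \ref{mainthm} stops short of the question as literally stated.

The idea of combining two fibrations is that of \cite{SD,CZ}. The use of endomorphisms to move points over finite fields onto rational curves goes back to F. Bogomolov and Yu. Tschinkel \cite{BT05}. At a ramified place, control of the reduction of a point is far from enough. We use birational automorphisms of $X$ that expand small $p$-adic discs, and we show that rational surfaces pass through every $p$-adic open set (\S\ref{local}). A recurrence argument then allows us to modify an adelic point at one place without changing it at the others (\S\ref{global}).

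\section{Preliminaries}
Throughout, $F$ is a finite extension of $\Q_p$ containing $\omega$, with $p\neq3$. We write $v$ for its normalised valuation, $\m$ for its maximal ideal and $\kappa$ for its residue field. The sign $\equiv$ between units means congruence modulo $\m$. Every element of $1+\m$ is a cube. We set $\p=\m\cap\Z[\omega]$ and $\Fp=\Z[\omega]/\p$. This field has at least $4$ elements and contains all sixth roots of unity of $\bar\kappa$.

\subsection{Complex multiplication}\ \\
Let $E_d$ be the twist of $E$ given by $a_0a_1a_2=ds^3$. The fixed points of $\mu_3$ are the points $f_i$ where $a_i=s=0$, for $i\in\Z/3$. We take $f_0$ as origin and identify the group $\Phi=\{f_0,f_1,f_2\}$ with $\Z/3$. Cyclic permutations of the $a_i$ are the translations by $\Phi$. The function $a_i/a_j$ has divisor $3(f_i)-3(f_j)$, and $\zeta=s/a_1$ is a parameter at the origin. We let $\alpha\in\Z[\omega]$ act on $E_d$ with derivative $\alpha$. If $d$ is a unit of $F$, then $E_d$ has good reduction.

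\begin{lem}\label{cyclic}
Let $d$ be a unit. The $\Z[\omega]$-module $E_d(\kappa)$ is cyclic, and it is killed by some $\nu\notin\p$.
\end{lem}
\begin{proof}
The Frobenius $\pi$ commutes with $\Z[\omega]$, hence belongs to it. It is inseparable, so $\pi\in\p$. Take $\nu=\pi-1$. Every divisor $\alpha$ of $\nu$ is a separable isogeny, so its kernel has $N(\alpha)$ elements. Therefore $E_d(\kappa)=\ker\nu\simeq\Z[\omega]/\nu$.
\end{proof}

\subsection{The Hesse pencil}\ \\
We recall classical facts, cf. \cite{AD}, which hold in every characteristic other than $3$. Let $H_t$ be the cubic $x_0^3+x_1^3+x_2^3=tx_0x_1x_2$ with origin $(0:1:-1)$. The singular members ($t^3=27$ or $t=\infty$) are triangles whose sides have coefficients in $\Z[\omega]$. On a smooth member, the $3$-torsion points are the flexes, which are the points with a zero coordinate. The translations by flexes are generated by the cyclic shift of coordinates and by $\textup{diag}(1,\omega,\omega^2)$. We denote by $T$ the flex giving the latter. Moreover
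\begin{equation}\label{tangent}
-2x=\big(x_i(x_{i+1}^3-x_{i+2}^3)\big)_{i\in\Z/3}.
\end{equation}

Let $t\in F$ with $|t|>1$. Then $H_t$ is the Tate curve $\mathbb{G}_m/\tau^{3\Z}$, where $\tau\in\m$ is determined by a relation $t^{-1}\in\tau+\tau^2\Z[[\tau]]$. The uniformisation is
$$\Psi(u)=\Big(\sum_{n\equiv i\ (3)}(-u)^n\tau^{(n-1)(n-2)/2}\Big)_{i\in\Z/3}.$$
One has $\Psi(\omega)=T$, and $\Psi(\tau u)=(x_1:x_2:x_0)$ if $\Psi(u)=(x_0:x_1:x_2)$. Reading off leading terms gives
\begin{equation}\label{leading}
\Psi(u)\approx\big(\tau u^{-1}(1-u^3):-1:u\big)\qquad\text{for }0\leq v(u)<v(\tau).
\end{equation}
Here $\approx$ denotes equality up to analytic factors $1+h$, where $|h|$ is bounded by a constant $<1$ when the valuations of the variables are fixed.

\subsection{Subdivision of polydiscs}\ \\
By a \emph{change of coordinates} on $\m^n$ we mean a bijection given by integral power series whose Jacobian is a unit. It is an isometry. The \emph{wall} of $\m^n$ is the subset $t_1=0$. Its complement is the union of the \emph{slices} $t_1\in c(1+\m)$ with $c\in\m\setminus\{0\}$. We identify a slice with $\m^n$ by means of $(t_1/c-1,t_2,\dots,t_n)$.

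\begin{lem}\label{subdivision}
Consider a procedure which, given a polydisc, either stops, or changes coordinates and is then applied to each slice. Apply it to $\m^n$. Then every non-empty open set $U\subset\m^n$ meets a polydisc on which the procedure stops, or meets one of the walls.
\end{lem}
\begin{proof}
Suppose not, and let $B\subset U$ be a closed ball of radius $\rho$. The inclusion in $\m^n$ of each polydisc that occurs does not increase distances. As $B$ meets no wall, each point of $B$ satisfies $|t_1|>\rho$ at every stage. This condition removes a fixed positive proportion of every polydisc, and the part removed is a union of slices together with the wall. Hence $B$ has measure $0$, which is absurd.
\end{proof}

\section{The threefold and its birational automorphisms}

\subsection{Construction of Beauville}\ \\
We work over $\Q(\omega)$ and write $(P_0,P_1,P_2)$ for a point of $E^3$. Over each $o\in\Phi^3$ the threefold $X$ contains an \emph{exceptional plane} $\Pi_o\simeq\P^2$. The group
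$$G=\Phi^3\rtimes\GL_3(\Z[\omega])$$
acts on $X$ and permutes these planes transitively.

Let $(a_{r,0},a_{r,1},a_{r,2})$ be the coordinates of $P_r$ with $s=1$. Then $X$ is birational to the variety of $3\times3$ matrices $(a_{r,i})$, taken up to a scalar, whose rows have sum zero and have the same non-zero product. Any permutation of the entries that preserves the partition into rows defines an element of $G$.

\subsection{A second description}\ \\
Let $H$ be the Hesse pencil over the open set $t^3\neq27$ of the affine line. Let $\A$ be the quotient of the fibre square of $H$ by the section $(T,T)$. It is an abelian scheme. The fibre square and its connection with $E^3$ were studied by C. Schoen \cite{Schoen86,Schoen88}; we need the following explicit form of the connection.

\begin{lem}\label{hesse}
For $x,y\in H_t$ put $z=-x-y$. The formula
$$a_{r,i}=x_i\,y_{i+r}\,z_{i+2r}\qquad(r,i\in\Z/3)$$
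defines a birational map $\A\dashrightarrow X$ which contracts no divisor.
\end{lem}
\begin{proof}
The formula defines an isogeny from the torus of $(\P^2)^3$ onto the torus of matrices with equal row products, modulo scalars. Its kernel is generated by $\textup{diag}(1,\omega,\omega^2)$ acting on all three factors. The vanishing of the row sums is a linear system in $z$ with determinant
$$\pm\big(y_0y_1y_2\textstyle\sum x_i^3-x_0x_1x_2\sum y_i^3\big).$$
So $x$ and $y$ lie on the same $H_t$, and by symmetry so does $z$. The solution is $z=-y$ when $x$ is the origin, and $z=-x$ when $y$ is the origin. Hence $z=-x-y$, and the map is birational.

The compactified fibre square has only nodes and has trivial dualising sheaf \cite{Schoen88}. Its $3$-form is invariant under $(T,T)$. It therefore descends to a regular $3$-form on $X$, which has no zero on $\A$. A divisor of $\A$ contracted in the smooth variety $X$ would be a zero of this form.
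\end{proof}

In the other direction, we have
\begin{equation}\label{cubes}
(x_i^3)_i=\Big(\prod_ra_{r,i}\Big)_i,\qquad (y_i^3)_i=\Big(\prod_ra_{r,i-r}\Big)_i\qquad\text{in }\P^2,
\end{equation}
and $t=\sum_i\prod_ra_{r,i}$ when the row products are $1$.

Let $M\subset\GL_2(\Z)$ be the group of matrices whose two row sums are congruent modulo $3$. Its action on $(x,y)$ preserves $\langle(T,T)\rangle$, so $M$ acts on $\A$. We denote by $\Gamma$ the group of birational automorphisms of $X$ generated by $G$ and $M$. Since the canonical bundle of $X$ is trivial, all elements of $\Gamma$ are isomorphisms in codimension $1$. Permutations of $x,y,z$, their simultaneous negation, and cyclic shifts of the coordinates of $x$ or $y$ only permute the entries $a_{r,i}$. These operations belong to $G$.

We say that $\Pi_o$ is \emph{ramified} if $o_0+o_1+o_2\neq0$.

\begin{lem}\label{divisors}
\begin{enumerate}
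\item The group $M$ permutes the ramified exceptional planes.
\item The divisors $x_i=0$ and $y_i=0$ of $\A$ correspond to $\Pi_{(i,i,i)}$ and $\Pi_{(i,i-1,i-2)}$.
\item Each divisor of $\A$ on which $y$ is a cyclic shift of $x$ corresponds to a divisor $P_{r+1}-P_r=f_1$ of $X$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{cubes}, the fibre square of $H$ is birational to the cover of $X$ obtained by extracting a cube root of $\prod_ra_{r,1}/a_{r,2}$. Modulo $3$, this function has order $o_0+o_1+o_2$ along $\Pi_o$ and order $0$ along every other divisor. As $M$ lifts to the cover, we get (1).

Assertion (2) follows by locating the vanishing entry in each row. For (3), suppose that $y_j=x_{j+e}$ for all $j$, and write $e=2r+1$. Then $a_{r+1,i+1}=a_{r,i}$ for all $i$.
\end{proof}

Given an exceptional plane $\Pi$, we call $\gamma\in\Gamma$ \emph{admissible} (for $\Pi$) if $\gamma\Pi$ is again an exceptional plane. An admissible $\gamma$ may be followed by any element of $G$, and by any element of $M$ if $\gamma\Pi$ is ramified.

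\subsection{Local coordinates}\ \\
A point of $X(F)$ outside the exceptional planes comes from a triple in $E_d(F)^3$ for some $d$. We identify $E_d$ with $E$ over $\bar F$. If $P_r$ reduces to $f\in\Phi$, we put $\zeta_r=\zeta(P_r-f)$ and call $v(\zeta_r)$ the \emph{depth} of $P_r$. Otherwise the depth is $0$. Depth $0$ means that the entries of the $r$-th row have equal valuations, and then $d$ can be chosen to be a unit.

A point is an \emph{axis point} if $P_0,P_1$ have positive depth and $P_2$ has depth $0$. An \emph{axis box} is obtained by prescribing $\zeta_0,\zeta_1\neq0$ up to $1+\m$ and the reduction of $P_2$. By Lemma \ref{cyclic} and Euclid's algorithm, a point for which some $P_r$ has depth $0$ is $G$-equivalent to an axis point.

A point is a \emph{corner point at $o$} if the triple reduces to $o\in\Phi^3$. Then $\zeta_0/\zeta_2$, $\zeta_1/\zeta_2$, $\zeta_2^3$ are $F$-analytic coordinates on $X$, in which $\Pi_o$ is given by $\zeta_2^3=0$. A \emph{corner box} is obtained by prescribing their classes in $F^*/(1+\m)$. The \emph{rank} of a corner point is the dimension over $\Fp$ of the span of the coordinates of the reduction of $(\zeta_0:\zeta_1:\zeta_2)\in\P^2(F)$.

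Finally, a point of $\A(F)$ with $|t|>1$ is given by $x=\Psi(u_1)$, $y=\Psi(u_2)$ with $u_1/u_2\in F$ and $u_2^3\in F$. A \emph{Tate box} is obtained by prescribing $\tau,u_1,u_2$ up to $1+\m$. Each kind of box is a copy of $\m^3$. The group $M$ acts by monomials in $u_1,u_2$, so it maps Tate boxes to Tate boxes by changes of coordinates.

Suppose that $v(u_1),v(u_2)$ are not both in $v(\tau)\Z$. Using the elements of $G$ listed above, we can arrange that $z=\Psi(u_0/\tau)$ with
\begin{equation}\label{normal}
u_0u_1u_2=\tau,\qquad v(u_0)>0,\quad v(u_1)>0,\quad v(u_2)\geq0.
\end{equation}

\begin{lem}\label{boxes}
Consider a Tate box satisfying \eqref{normal}. The map $\A\dashrightarrow X$ identifies it, by a change of coordinates, with the following subset of $X(F)$.
\begin{enumerate}
\item[(a)] If $v(u_2)>0$: a corner box at $o^*=(0,2,0)$, with $\zeta_r\approx\pm u_r$. All corner boxes at $o^*$ arise.
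\item[(b)] If $v(u_2)=0$ and $u_2^3\not\equiv1$: an axis box, with $a_{2,0}/a_{2,2}\approx-u_2^3$. All axis boxes in which $P_0,P_1$ reduce to $f_0,f_2$ arise.
\item[(c)] If $u_2^3\equiv1$: a polydisc with coordinates
$$\zeta_2^3\approx\pm(1-u_2^3),\qquad \zeta_0/\zeta_2\approx\pm u_0/u_2,\qquad \zeta_1/\zeta_2\approx\pm u_1/u_2,$$
up to factors that are powers of $u_2^3$. Its wall $\zeta_2^3=0$ lies in an exceptional plane, and its slices are corner boxes.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\delta_r=1-u_r^3$. By \eqref{leading},
$$x\approx(u_0u_2\delta_1:-1:u_1),\quad y\approx(u_0u_1\delta_2:-1:u_2),\quad z\approx(u_0:u_1u_2\delta_0:-1).$$
After division by $\tau$, the matrix is
$$(a_{r,i})\approx\begin{pmatrix}
u_0^2\delta_1\delta_2&\delta_0/u_0&-1/u_0\\
\delta_1/u_1&-1/u_1&u_1^2\delta_0\delta_2\\
u_2^2\delta_0\delta_1&\delta_2/u_2&-1/u_2
\end{pmatrix}.$$
The row products are $\approx-\delta_0\delta_1\delta_2$, and $\delta_r\approx1$ if $v(u_r)>0$. This gives the stated formulas. In case (b) it also gives $\zeta_r\approx\pm\delta_2^{1/3}u_r$ for $r=0,1$, and $a_0/a_2$ is an \'etale coordinate on the reduction of $E$ outside $\Phi$. As $p\neq3$, the Jacobian is a unit in each case.
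\end{proof}

\section{Rational surfaces through $p$-adic open sets}\label{local}
For an open set $U\subset X(F)$ and $\gamma\in\Gamma$, we denote by $\gamma U$ the image of the part of $U$ on which $\gamma$ is a local isomorphism. A point of $X(F)$ is called \emph{unbalanced} if $P_1\in\Phi$ while $P_0,P_2\notin\Phi$ have different depths. Our aim is to move an arbitrary open set onto an unbalanced point.

\subsection{Axis points}\ \\
The next proposition is the heart of the argument.

\begin{prop}\label{axis}
Let $\Pi$ be an exceptional plane. If an open set $U$ contains an axis point, then $\gamma U$ contains an unbalanced point for some admissible $\gamma$.
\end{prop}
\begin{proof}
Call a \emph{leaf} the image of a map from $\m^2$ to an axis box, given by integral power series whose linear part has rank $2$ modulo $\m$. The set $U$ meets a leaf. We describe a procedure on leaves as in Lemma \ref{subdivision}. Differentials are taken at the centre and modulo $\m$.

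\emph{Step 1: we arrange that $dP_2\neq0$ on the leaf.} Translate $P_0,P_1$ so that they reduce to $f_0,f_2$. Translate $P_2$ by an element of $\Phi$ so that the current image of $\Pi$ is ramified. We are now in case (b) of Lemma \ref{boxes}, and $dP_2$ is a non-zero multiple of $d\log u_2$. Choose integers $m,m'$, not both divisible by $p$, such that $u_1^{3m}\tau^{-3m'}\equiv1$. To do so, take a primitive relation between $v(u_1)$ and $v(\tau)$ and multiply it by $\#\kappa^*$. The element $(x,y)\mapsto(x,y+3mx)$ of $M$ maps the box to itself by
$$u_2\longmapsto u_2\cdot u_1^{3m}\tau^{-3m'}.$$
The forms $d\log u_2$ and $d\log u_2+3m\,d\log u_1-3m'\,d\log\tau$ are linearly independent, so they cannot both vanish on a leaf. Either the leaf or its image therefore has the required property.

\emph{Step 2: we subdivide.} After exchanging $P_0$ and $P_1$ if necessary, the box coordinates attached to $P_2$ and $\zeta_0$ are coordinates on the leaf. Take $\nu$ as in Lemma \ref{cyclic} and apply the element $P_1\mapsto P_1+\nu P_2$ of $G$. The reduction of $P_1$ is unchanged. The old $\zeta_1$ is a power series with coefficients in $\m$, and $\nu$ is \'etale on the reduction of $E_d$. So the new $\zeta_1$, viewed as a function with values in $\m$, has differential $\nu\,dP_2$ up to a unit. We may use it as first coordinate on the leaf in place of $P_2$.

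Each slice $\zeta_1\in c(1+\m)$ is then a leaf in an axis box, parametrised by the box coordinates attached to $\zeta_0$ and $\zeta_1$. The wall consists of unbalanced points. The procedure never stops, and Lemma \ref{subdivision} gives the result.
\end{proof}

\subsection{Corner points}\ \\
Two kinds of corner points can be turned directly into axis points.

\begin{lem}\label{rank}
Let $o\neq o'$ in $\Phi^3$. If $U$ contains a corner point at $o'$ of rank at least $2$, then $\gamma U$ contains an axis point for some $\gamma$ admissible for $\Pi_o$.
\end{lem}
\begin{proof}
We may assume that the point lies over the generic point of $X$, and that $o'=(0,0,0)$. The map $\SL_3(\Z[\omega])\to\SL_3(\Fp)\times\SL_3(\mathbb{F}_3)$ is onto. Hence we can make $\Pi_o$ ramified while acting on the reduction of $(\zeta_0:\zeta_1:\zeta_2)$ by any matrix over $\Fp$ with determinant in $\mu_3$. The $r$-th row is $\approx(-\zeta_r^2,\zeta_r^{-1},-\zeta_r^{-1})$, so \eqref{cubes} gives
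$$(x_i^3)_i\approx(-\zeta_0^3\zeta_1^3\zeta_2^3:1:-1),\qquad(y_i^3)_i\approx(\zeta_0^3:\zeta_1^3:\zeta_2^3).$$
We shall apply the element of $M$ given by
$$(x',y',z')=(3y-x,\ x-2y,\ -y).$$
It suffices to ensure that some row of the new matrix has entries of equal valuation.

\emph{Rank $3$.} The reduction $\bar y$ lies on no line defined over $\Fp$, so $H_t$ has good reduction. The point $\bar x$ is a flex. If $6\bar y\neq0$ and $9\bar y\neq0$, then none of $x',y',z'$ reduces to a flex, and all entries of the new matrix are units. By \eqref{tangent}, the point $-2\bar y$ has no zero coordinate, so $6\bar y\neq0$. If $9\bar y=0$, then $-2\bar y$ is a translate of $\bar y$ by a flex, so that
$$\bar y_0(\bar y_1^3-\bar y_2^3)\,\bar y_{e+1}=\omega^k\,\bar y_1(\bar y_2^3-\bar y_0^3)\,\bar y_e$$
for some $e,k\in\Z/3$. This set of nine equations is unchanged when the coordinates are multiplied by cube roots of unity. For fixed $\bar y_0,\bar y_1$ with ratio outside $\Fp$, each is a non-trivial equation of degree at most $4$ in $\bar y_2$. So at most $36$ values of $\bar y_2$ are excluded. We may replace $\bar y_2$ by any of the $3(\#\Fp)^2\geq48$ elements of $\mu_3\bar y_2+\Fp\bar y_0+\Fp\bar y_1$.

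\emph{Rank $2$.} Arrange that $v(\zeta_0)>v(\zeta_1)=v(\zeta_2)$. The residue $\rho$ of $-\zeta_2/\zeta_1$ is not in $\Fp$, so $\rho^6\neq1$. We may replace $\rho$ by any of the at least $12$ elements of $\Fp^*\rho+\Fp$, so we may assume that $\rho^9\neq1$. Now $|t|>1$, and $x,y$ have Tate coordinates that are units with cubes $\equiv1$ and $\equiv\rho^3$. The Tate coordinates of $x',y',z'$ are then units with cubes $\equiv\rho^9,\rho^{-6},\rho^{-3}$, none of which is $1$. By \eqref{leading}, the three entries $x'_iy'_{i+1}z'_{i+2}$ all have valuation $v(\tau)$.
\end{proof}

\begin{lem}\label{tube}
Let $o\neq o'$ in $\Phi^3$. If $U$ meets $\Pi_{o'}$, then $\gamma U$ contains an axis point for some $\gamma$ admissible for $\Pi_o$.
\end{lem}
\begin{proof}
The set $U$ contains corner points at $o'$ with fixed non-zero ratios $\zeta_r/\zeta_2$ and with $\zeta_2^3\in F^*$ arbitrary, provided it is small enough. By Lemma \ref{rank} we may assume that their rank is $1$. Acting by $G$, we arrange that $b=v(\zeta_1/\zeta_2)>0$ and $o'=o^*$. The plane $\Pi_{o^*}$ is ramified, so after a reflection about $o^*$ if necessary, $\Pi_o$ is ramified as well.

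Take $\zeta_2^3$ to be a non-cube of valuation $3^{e+1}$ with $e$ large. By Lemma \ref{boxes}(a) we have $v(u_2)=3^e$ and $v(u_1)=3^e+b$, and $u_2^3$ is not a cube in $F$. Let $\alpha,\beta$ be coprime integers with $\alpha v(u_1)+\beta v(u_2)=0$. Then $3\mid\alpha$ and $3\nmid\beta$, so $(\alpha,\beta)$ is the second row of a matrix in $M$. After applying this matrix, $y$ has the unit $u_1^\alpha u_2^\beta$ as Tate coordinate. Its cube is $(u_1/u_2)^{3\alpha}(u_2^3)^{\alpha+\beta}$, which is not a cube in $F$ and hence is $\not\equiv1$. The group generated by the two valuations modulo $v(\tau)$ is unchanged, and so is non-zero. We are in case (b) of Lemma \ref{boxes}.
\end{proof}

\begin{prop}\label{dense}
For every non-empty open set $U\subset X(F)$ there is $\gamma\in\Gamma$ such that $\gamma U$ contains an unbalanced point.
\end{prop}
\begin{proof}
By Proposition \ref{axis} and Lemmas \ref{rank} and \ref{tube}, it is enough to find a translate of $U$ that contains an unbalanced point, an axis point, a corner point of rank at least $2$, or a point of an exceptional plane. So we may assume that $U$ meets a corner box. We describe a procedure on corner boxes.

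Translate the box to $o^*$ and regard it as a Tate box. Put $n=v(\tau)$. The valuations $v(u_1),v(u_2)$ generate a cyclic subgroup of $\Q/n\Z$ of order $N\geq3$, and $N=3$ only if the three depths are equal. Choose coprime $\alpha,\beta$ with $\alpha v(u_1)+\beta v(u_2)=0$.

Suppose that $3\nmid\alpha+\beta$. Then $(\alpha,\beta)$ is the second row of a matrix in $M$, which leads to case (b) or (c) of Lemma \ref{boxes}. In case (b) we stop. In case (c) the wall lies in an exceptional plane and the slices are corner boxes.

Suppose that $3\mid\alpha+\beta$. Then $(\alpha,\beta)$ is the difference of the rows of a matrix in $M$, so we may assume that $v(u_1)=v(u_2)$ modulo $n$. For each unit $k$ modulo $3N$, some matrix of $\SL_2(\Z)$ maps $(1,1)$ to $(k,k)$ modulo $3N$, and this matrix lies in $M$. Hence we can reach $v(u_1)=v(u_2)=n/N$. This is a corner box with
$$v(\zeta_1)=v(\zeta_2)=n/N\leq v(\zeta_0)=n-2n/N.$$
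If its points have rank at least $2$, we stop. Otherwise translate it to $(0,0,0)$, choose $\lambda\in\Z[\omega]$ with $\zeta_1/\zeta_2\equiv\lambda$, and apply $P_1\mapsto P_1-\lambda P_2$. The new ratio $\zeta_1/\zeta_2$ differs from the old one by $-\lambda$ and a series with coefficients in $\m$. We take it as first coordinate. The slices are corner boxes, and if $N>3$ the wall consists of unbalanced points.

In every slice produced, the depths are not all equal. Starting from a slice that meets $U$, we therefore always have $N>3$. Lemma \ref{subdivision} concludes the proof.
\end{proof}

\section{Weak approximation}\label{global}
Let $K$ be a number field containing $\omega$, so that its archimedean places are complex. Let $S$ be a non-empty finite set of places of $K$ not above $3$. We denote by
$$\U\subset\prod_{v\in S}X(K_v)$$
the complement of the closure of $X(K)$. It is open. If $(\xi_v)\in\U$ and $\gamma\in\Gamma$ is a local isomorphism at every $\xi_v$, then $(\gamma\xi_v)\in\U$.

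A $K_v$-point of a variety over $\Q(\omega)$ is called \emph{general} if it lies over the generic point. By Baire's theorem, general points are dense among smooth points. Every $\gamma\in\Gamma$ is a local isomorphism at general points of $X$ and at general points of prime divisors of $X$, and it maps these to points of the same kind.

\subsection{Changing one component}\ \\
Fix an exceptional plane $\Pi$ and a place $v\in S$. For the places $w\neq v$ of $S$, fix points $\xi_w$, each of which is general in $X$ or in $\Pi$. For $\gamma\in\Gamma$ consider the open set
$$U_\gamma=\{\xi\in X(K_v)\ :\ (\xi,(\gamma\xi_w)_{w\neq v})\in\U\}.$$
We have $\gamma'U_\gamma\subset U_{\gamma'\gamma}$.

\begin{prop}\label{slide}
Assume either that $v$ is complex and $U_1\neq\emptyset$, or that $v$ is finite and $U_\gamma$ contains an unbalanced point for some admissible $\gamma$. Then $U_1$ meets $\Pi$.
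\end{prop}
\begin{proof}
It suffices to show that $U_\gamma$ meets $\gamma\Pi$ for some admissible $\gamma$. We are free to compose $\gamma$ with elements of $G$, and we write $\gamma\Pi=\Pi_o$.

\emph{Recurrence.} Let $\varphi\in M$ be the map $(x,y)\mapsto(x+3y,y)$. Suppose that $o$ is of the form $(i,i,i)$ or $(i,i-1,i-2)$. By Lemma \ref{divisors}(2), the points $\eta_w=\gamma\xi_w$ lie in $\A$. Since $(\varphi-1)^2=0$, we have $\varphi^m\eta_w=\eta_w+m(\varphi\eta_w-\eta_w)$ in the compact group of $K_w$-points of a fibre. So there is an infinite set $R\subset\Z$, with $R=-R$, along which $\varphi^{-m}\eta_w\to\eta_w$ for all $w\neq v$.

Let $\xi^{(m)}$ tend to a point of $U_\gamma$ as $m\to+\infty$, or as $m\to-\infty$, in $R$. Then $(\xi^{(m)},(\varphi^{-m}\eta_w))\in\U$ for $|m|$ large. Applying $\varphi^m$, we obtain
\begin{equation}\label{return}
\varphi^m\xi^{(m)}\in U_\gamma,
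\end{equation}
provided that this point is general on a divisor.

\emph{Complex places.} Take $\gamma\in G$ with $o=(0,0,0)$, and a general point $(t,x,y)$ of $U_\gamma$. The solutions $y'\in H_t(\mathbb{C})$ of $x+3my'=0$ become dense as $m$ grows, so we can choose them tending to $y$. The image of $(t,x,y')$ under $\varphi^m$ is $(t,0,y')$. A small perturbation of $(t,y')$ makes it a general point of $\Pi_o$, and \eqref{return} applies.

\emph{Coordinates at a finite place.} Put $F=K_v$. We may assume that the unbalanced point is general on the divisor $D=\{P_1=0\}$, that $P_0$ reduces to $0$, and that $P_0$ is deeper than $P_2$. Near this point, the middle row is $(-\zeta_1^2,\zeta_1^{-1},-\zeta_1^{-1})$ up to factors $1+O(\zeta_1^3)$. Thus $t$ has a simple pole along $D$. By \eqref{cubes}, the points $x$ and $y$ tend to smooth points of the triangle $H_\infty$ on the sides $x_0=0$ and $y_1=0$. Hence
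$$x=\Psi(u),\qquad y=\Psi(\theta/\tau),$$
where $u^3$ and $u/\theta$ are invertible $F$-analytic functions near our point. On $D$ they satisfy
\begin{equation}\label{onD}
u^3=\frac{a_{0,2}\,a_{2,2}}{a_{0,1}\,a_{2,1}},\qquad\theta^3=\frac{a_{0,0}\,a_{2,1}}{a_{0,2}\,a_{2,0}}.
\end{equation}
These two functions on $D$ are algebraically independent. So $\tau,u^3,u/\theta$ are local coordinates, with $D=\{\tau=0\}$. As $P_0$ is deeper than $P_2$, we have $v(\theta)\neq0$.

\emph{First move.} Negate both $P_0$ and $P_1$ if necessary, so that $o_1-o_0\neq1$. Then translate $P_2$ by an element of $\Phi$ so that $o_0+o_1+o_2=0$. The assumptions of the last paragraph are preserved, and $o$ now has the form required for recurrence.

Keep $u$ and $\theta$ fixed, and let $\xi^{(m)}$ be the point with
$$\tau=u\,\theta^{3m-1}\in F.$$
For the appropriate sign of $m\in R$, we have $\tau\to0$. At $\varphi^m\xi^{(m)}$ the first Tate coordinate is $u\theta^{3m}=\tau\theta$, so that $y$ is a cyclic shift of $x$. Varying $u$ and $\theta$ slightly, we cover an open subset of the corresponding divisor. By \eqref{return} and Lemma \ref{divisors}(3), the set $U_\gamma$ contains a general point $\xi$ of a divisor $P_{r+1}-P_r=f_1$.

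By Lemma \ref{boxes}(a), $\xi$ is a corner point at some $o'$. Its depths are $\epsilon,\epsilon$ and $v(\tau)-2\epsilon>\epsilon$, where $\epsilon=|v(\theta)|$. The largest one is that of $P_{r+2}$, since $P_r$ and $P_{r+1}$ have the same depth.

\emph{Second move.} We have $o_{r+1}-o_r\neq1$. Hence we can choose a sign and integers $\alpha,\beta$ such that the element of $G$ defined by
$$P_1'=\pm(P_{r+1}-P_r-f_1),\quad P_0'=P_{r+2}-o'_{r+2}+\alpha P_1',\quad P_2'=P_r-o'_r+\beta P_1'$$
maps $o$ to $(1,1,1)$. Apply it. Recurrence is again available. The point $\xi$ is now general on $D$, both $P_0$ and $P_2$ reduce to $0$, and $P_0$ is the deeper one. So $v(\theta)\neq0$ as before. This time \eqref{onD} also gives $u^3\equiv1$, whence $u\in F$.

We may therefore take $\tau=(u\theta^{3m})^{-1}$, with the sign of $m\in R$ chosen so that $\tau\to0$. At $\varphi^m\xi^{(m)}$ we have $x=\Psi(\tau^{-1})$, which is a flex with $x_1=0$. As before, this point can be taken general on the divisor $x_1=0$. That divisor is $\Pi_{(1,1,1)}=\gamma\Pi$, and \eqref{return} completes the proof.
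\end{proof}

\begin{prop}\label{general}
Assume that $v$ is finite, that every $\xi_w$ is general in $X$, and that $U_1\neq\emptyset$. Then $U_1$ meets every exceptional plane.
\end{prop}
\begin{proof}
Here Proposition \ref{slide} can be applied to any exceptional plane and to any translate of $(\xi_w)$. Let $\Gamma'$ be the set of $\gamma\in\Gamma$ such that $U_\gamma$ meets some exceptional plane. It is non-empty by Propositions \ref{dense} and \ref{slide}.

If $\gamma\in\Gamma'$, then $U_\gamma$ meets every exceptional plane, by Lemma \ref{tube} and Propositions \ref{axis} and \ref{slide}. In particular it contains a general point of a ramified one, so $M\gamma\subset\Gamma'$ by Lemma \ref{divisors}(1). Clearly $G\gamma\subset\Gamma'$ too. Therefore $\Gamma'=\Gamma$, and $1\in\Gamma'$.
\end{proof}

\subsection{The main result}\ \\
We can now bring all the components onto a single plane.

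\begin{thm}\label{WA}
Let $K$ be a number field containing $\omega$. Then $X(K)\neq\emptyset$, and $X_K$ satisfies weak approximation off the places above $3$.
\end{thm}
\begin{proof}
Fix an exceptional plane $\Pi\simeq\P^2$. It has rational points. Suppose that $\U\neq\emptyset$ for some $S$, and choose $(\xi_v)\in\U$ with all components general in $X$.

Let $v\in S$ be finite. By Proposition \ref{general}, the corresponding set $U_1$ meets an exceptional plane other than $\Pi$. By Lemma \ref{tube}, it contains a general point of $X$ which some element admissible for $\Pi$ maps to an axis point. Replace $\xi_v$ by this point. The other components do not change, so we can do this for all finite $v\in S$ in turn.

Now go through $S$ a second time. At each place $v$, the other components are general in $X$ or in $\Pi$. By Propositions \ref{axis} and \ref{slide}, we can replace $\xi_v$ by a general point of $\Pi$ while staying in $\U$. In the end $\U$ meets $\prod_{v\in S}\Pi(K_v)$. Weak approximation on $\P^2$ gives a point of $\Pi(K)$ in $\U$, contrary to the definition of $\U$.
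\end{proof}

\subsection{Examples of higher dimension}\ \\
Because Theorem \ref{WA} holds over every extension, it also applies to Weil restrictions of $X$.

\begin{cor}\label{forms}
For every $i\geq3$ there is a smooth projective variety $V$ over $\Q(\omega)$ such that
\newline \indent - $\H^i(V,\O_V)\neq0$ and $V$ has Kodaira dimension $i-3$;
\newline \indent - over every finite extension $K$ of $\Q(\omega)$, the variety $V$ has rational points and satisfies weak approximation off the places above $3$.
\end{cor}
\begin{proof}
For $i=3$ take $V=X$. Otherwise let $Y\to\P^{i-3}$ be a smooth double cover, branched in a degree large enough for $Y$ to be of general type with a non-zero form $\eta$ of top degree. Let $\iota$ act on $X\times X\times Y$ by exchanging the first two factors and by the covering involution. Let $V$ be a resolution of the quotient.

If $\Omega_1,\Omega_2$ are the $3$-forms of the two copies of $X$, then $(\Omega_1-\Omega_2)\wedge\eta$ is invariant under $\iota$. It descends to a non-zero regular $i$-form on $V$, so $\H^i(V,\O_V)\neq0$. The fixed locus of $\iota$ has codimension $4$. Hence the quotient has canonical singularities, and $V$ has the Kodaira dimension of $Y$.

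Outside the branch locus, the quotient is smooth over $\P^{i-3}$. Its fibre over a rational point $b$ is the Weil restriction of $X$ from the \'etale quadratic $K$-algebra defined by $Y_b$. This fibre has rational points and satisfies weak approximation off the places above $3$, by Theorem \ref{WA}. Given finitely many local points of $V$, we first approximate their images by some $b\in\P^{i-3}(K)$. By the implicit function theorem, the fibre over $b$ has local points close to the given ones, and we approximate these in turn.
\end{proof}

\section{Remarks on related questions}
\subsection{The role of the dimension}
The obstruction of \cite{BN} shows that the argument cannot have a direct analogue for K3 surfaces. The place where dimension $3$ is used is Step 1 of Proposition \ref{axis}. An axis box has two small coordinates, so some monomial in them is a unit, and this unit acts on the third coordinate. Near a curve on a surface there is only one small coordinate.

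\subsection{A related question}
At a place above $3$ the action of $\mu_3$ is wild, and the three fixed points of $E$ have the same reduction. Lemma \ref{boxes} and Step 1 of Proposition \ref{axis} both fail there.

\begin{ques}
Does $X$, or some other Calabi--Yau threefold, satisfy weak approximation at all places over every finite extension of its field of definition?
\end{ques}

\end{document}
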